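\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\dive}{\operatorname{div}}
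\newcommand{\curl}{\operatorname{curl}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\title[Free-boundary Euler with surface tension]{Sharp local well-posedness for the free-boundary Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the incompressible free-boundary Euler equations with surface tension in $d\ge2$ dimensions are locally well-posed, in the sense of Hadamard, for velocities in $H^s$ and surfaces in $H^{s+1}$, for every $s>d/2+1$. The flow may be rotational, the domain may have any topology, and no additional regularity of the normal velocity is assumed. The exponents are optimal: an $H^s$ velocity forces an $H^{s+1}$ surface, and in three dimensions the a~priori estimate fails for every $0<s\le5/2$. The proof rests on one estimate for a linear system on the surface, which we obtain from an energy identity by duality and interpolation.
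\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the Sobolev regularity needed to solve the Euler equations for a rotational fluid whose free surface is subject to surface tension. Let $\cM$ be either $\RR^d$ or $\TT^{d-1}\times\RR$, where $d\ge2$ and $\TT=\RR/\mathbb Z$. The fluid occupies a bounded connected domain $\Om(t)\subset\cM$. Its boundary is the disjoint union of a free part $\Ga_1(t)$ and a smooth rigid part $\Ga_0$, which may be empty. The equations are
\begin{subequations}\label{euler}
\begin{alignat}{2}
\pa_tu+u\cdot\nabla u+\nabla p&=0&&\quad\text{in }\Om(t),\\
\dive u&=0&&\quad\text{in }\Om(t),\\
p&=\sigma\mathcal H&&\quad\text{on }\Ga_1(t),\\
\text{normal speed of }\Ga_1(t)&=u\cdot n&&\quad\text{on }\Ga_1(t),\\
u\cdot n&=0&&\quad\text{on }\Ga_0.
\end{alignat}
\end{subequations}
Here $u$ is the velocity, $p$ the pressure, $n$ the outer unit normal, $\sigma>0$ the coefficient of surface tension, and $\mathcal H$ the sum of the principal curvatures, taken positive for a ball.

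Without a boundary, the Euler equations are well-posed in $H^s$ for $s>d/2+1$. In three dimensions they are ill-posed for $s=5/2$ by Bourgain and Li \cite{BL}, and for $0<s<5/2$ by Luo \cite{Luo}. With a free boundary and $\sigma=0$, under the Rayleigh--Taylor condition, the range $s>d/2+1$ was reached by Wang, Zhang, Zhao, and Zheng \cite{WZZZ} for graphs. Ifrim, Pineau, Tataru, and Taylor \cite{IPTT} obtained it for general domains, together with continuous dependence. For $\sigma>0$ and irrotational flow under a graph, the same range is due to Alazard, Burq, and Zuily \cite{ABZ}. In that case dispersion allows one to go lower \cite{PN,Ai}.

For $\sigma>0$ and rotational flow, the known results require more. In three dimensions, solutions were constructed in $H^{4.5}$ by Schweizer \cite{Sch}, under a condition on the vorticity, and by Coutand and Shkoller \cite{CS}. Disconzi and Ebin \cite{DE} worked in $H^{3.5+\de}$. Shatah and Zeng \cite{SZ1,SZ2} developed a~priori estimates and an existence theory in the spaces $H^{3k/2}$, with $k$ an integer and $3k/2>d/2+1$. For $d=3$ this scale starts at $H^3$. In Lagrangian coordinates, a~priori estimates were obtained in $H^{3.5}$ by Ignatova and Kukavica \cite{IK}. Disconzi and Kukavica \cite{DK} lowered this to $H^3$, assuming that the normal velocity is initially in $H^4$ on the boundary. They proposed the exponent $2.5+\de$ and the construction of solutions as the next goals. With Tuffaha \cite{DKT}, they then proved a~priori estimates for $u(0)\in H^{2.5+\de}$ with normal component in $H^{2.5}$ on the boundary. The latter is still the trace regularity of an $H^3$ field, and solutions are not constructed there. For breakdown criteria see \cite{LZ,HLY}.

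Our aim is to prove existence, uniqueness, and continuous dependence for all $s>d/2+1$, with no extra hypothesis, and to show that this cannot be improved in three dimensions. To our knowledge, even the a~priori bound in terms of the $H^s$ norm alone is new for $d=3$ and $5/2<s<3$.

Following Shatah and Zeng, we evolve the mean curvature, modified by a multiple of the height, and we split off the rotational part of the velocity (see also \cite{CL}). The curvature and a companion variable, which plays the role of the good unknown of \cite{ABZ}, satisfy a transported Hamiltonian system. Its energy gives an estimate at one level of regularity, and its symplectic form gives a second one, $3/2$ derivatives lower. We interpolate between the two and then commute with the generator, in the manner of Kato \cite{Ka}. This reaches all the fractional levels that we need, and it controls differences of solutions as well. The regularizing change of variables is of the type introduced by Lannes \cite{La}. Continuous dependence follows from the Bona--Smith argument \cite{BS} in its dyadic form \cite{ABITZ}.

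Section~\ref{s:main} states the results, and Section~\ref{s:aux} collects product and elliptic estimates. In Section~\ref{s:pressure} we pass to a fixed domain and estimate the pressure. Section~\ref{s:linear} treats the linear surface system and Section~\ref{s:curl} the vorticity. The nonlinear estimates are closed in Section~\ref{s:close}, and solutions are constructed in Section~\ref{s:exist}. Section~\ref{s:proof} proves the main theorem, and the last section proves optimality.

\section{The setting and the main results}\label{s:main}

Fix a smooth bounded connected reference domain $\Om$, whose boundary is the disjoint union of $\Ga_0$ and a closed hypersurface $\Ga_1\ne\emptyset$. Denote its outer unit normal by $\nu$. Fix also a \emph{collar}, that is, a smooth embedding
\[
\Psi\colon\Ga_1\times[-b,b]\to\cM\setminus\Ga_0,\qquad \Psi(x,0)=x,
\]
such that $\Om$ lies on the side $y<0$ and Lebesgue measure equals $dS(x)\,dy$ in the coordinates $(x,y)$. Here $dS$ is the surface measure of $\Ga_1$. For a function $h$ on $\Ga_1$ with $\max|h|<b$, let $\Om_h$ be the domain obtained by moving $\Ga_1$ to $\Ga_h=\{y=h(x)\}$.

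Every domain with a $C^2$ free boundary is of this form. Indeed, take for $\Ga_1$ a smooth hypersurface that is $C^1$-close to the free boundary, and flow it along a smooth transversal field. If the volume density in the resulting coordinates $(x,y')$ is $\rho$, set $y=\int_0^{y'}\rho$.

\begin{notation}
We write $\norm{\cdot}_r$ for the norm of $H^r(\Om)$, the space of restrictions of $H^r(\cM)$. On $\Ga_1$ we set $\Lambda=(1-\Delta_{\Ga_1})^{1/2}$ and $|g|_r=\norm{\Lambda^rg}_{L^2}$. The $L^2(\Ga_1)$ pairing is $\langle\cdot,\cdot\rangle$, and $\Pi g$ is the mean of $g$ over $\Ga_1$. For functions on $\Ga_1$, the symbols $\nabla$, $\nabla^2$, and $\dive$ refer to the fixed metric of $\Ga_1$. Repeated indices are summed. For functions on varying domains, continuity and convergence are understood for suitable extensions to $\cM$.
\end{notation}

An \emph{$H^s$ solution} on $[0,T]$ is a solution of \eqref{euler} with $\Om(t)=\Om_{h(t)}$ such that $h$, $u$, and $p$ are continuous in time with values in $H^{s+1}$, $H^s$, and $H^{s-1/2}$, respectively. Our main result is the following.

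\begin{theorem}\label{T1}
Let $d\ge2$, $\sigma>0$, $s>d/2+1$, $M_0>0$, and $0<b_0<b$. There exist $T_*,C_0>0$, depending only on these numbers, $\Om$, and $\Psi$, with the following properties. Let $h_0\in H^{s+1}(\Ga_1)$, and let $u_0\in H^s(\Om_{h_0})$ be divergence-free and tangent to $\Ga_0$, with
\begin{equation}\label{data}
|h_0|_{s+1}+\norm{u_0}_{H^s(\Om_{h_0})}\le M_0,\qquad\max|h_0|\le b_0 .
\end{equation}
\begin{enumerate}
\item[(i)] There is a unique $H^s$ solution on $[0,T_*]$ with data $(h_0,u_0)$. It satisfies
\[
|h|_{s+1}+|\pa_th|_{s-1/2}+\norm{u}_{H^s(\Om(t))}+\norm{p}_{H^{s-1/2}(\Om(t))}\le C_0 .
\]
\item[(ii)] The map $(h_0,u_0)\mapsto(h,u)$ is continuous from the set \eqref{data}, with the topology of $H^{s+1}\times H^s$, to $C([0,T_*];H^{s+1}\times H^s)$.
\item[(iii)] If an $H^s$ solution satisfies $(h,u)\in H^{s'+1}\times H^{s'}$ at one time, where $s'>s$, then it is an $H^{s'}$ solution on its whole interval of definition.
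\end{enumerate}
\end{theorem}

The setting of \cite{DK} is the channel
\begin{equation}\label{channel}
\Om=\TT^2\times(0,1),\qquad\Ga_0=\{x_3=0\},\qquad\Ga_1=\{x_3=1\},\qquad h_0=0,
\end{equation}
with the collar $\Psi(x,y)=(x,1+y)$.

\begin{corollary}\label{C1}
Assume \eqref{channel}, let $s>5/2$, and let $\eta$ be the flow of $u$. Then
\[
\norm{\eta}_s+\norm{u\circ\eta}_s+\norm{\pa_t(u\circ\eta)}_{s-3/2}+\norm{p\circ\eta}_{s-1/2}\le C_0\qquad\text{on }[0,T_*],
\]
where $T_*$ and $C_0$ depend only on $s$, $\sigma$, and an upper bound for $\norm{u_0}_s$.
\end{corollary}

The next two statements show that neither exponent can be lowered.

\begin{theorem}\label{T2}
Let $s>r>d/2+1$. If an $H^r$ solution on $[0,T]$ satisfies $\int_0^T\norm{u}_{H^s(\Om(t))}^2\,dt<\infty$, then it is an $H^s$ solution. In particular, $h(0)\in H^{s+1}$.
\end{theorem}

\begin{theorem}\label{T3}
Assume \eqref{channel}, and let $\sigma>0$, $0<s\le5/2$, and $\ep>0$. There are a divergence-free $u_0\in C_c^\infty(\Om)$ and a time $t_*\in(0,\ep]$ such that the solution is smooth on $[0,t_*]$ and
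\[
\norm{u_0}_s\le\ep,\qquad\sup_{[0,t_*]}|h|_5\le\ep,\qquad\norm{u(t_*)}_{H^s(\Om(t_*))}\ge1/\ep .
\]
\end{theorem}

Thus, for $d=3$ and $s>0$, the a~priori estimate in $H^s$ holds if and only if $s>5/2$.

\begin{remark}
The theorem of \cite{DK} also bounds higher norms of time derivatives, such as $\norm{\pa_t(p\circ\eta)}_2$. No such bound can hold in terms of $\norm{u_0}_3$ alone, because $\pa_t(p\circ\eta)=-\sigma\Delta_{\Ga_1}u_{03}$ on $\Ga_1$ at $t=0$. We also note that our constants are not uniform as $\sigma\to0$, and that we prove Theorem~\ref{T3} only for $d=3$.
\end{remark}

\section{Auxiliary results}\label{s:aux}

\begin{notation}\label{n:const}
Rescaling time, we take $\sigma=1$. Through Section~\ref{s:exist} we fix exponents
\[
d/2+1<m<s\le m+1/2,
\]
numbers $M>0$ and $0<b_1<b$, and the open convex set
\[
\cO=\{h\in H^{m+1}(\Ga_1):|h|_{m+1}<M,\ \max|h|<b_1\}.
\]
Time intervals have length at most $1$. We call norms at level $m$ \emph{low} and norms at level $s$ \emph{high}. The constant in $\les$ may depend on $\Om,\Psi,m,s,\cO$ and on upper bounds for the low norms, but never on the high norms. Since $m$ is arbitrary, an estimate at level $m$ also holds at level $s$, with a constant depending on the high norms.
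\end{notation}

We use the following standard product rule, which follows from the paraproduct decomposition \cite[Chapter~2]{BCD}. On $\Om$ or $\Ga_1$, of dimension $d'$, assume that $r_1+r_2\ge0$, $r\le\min(r_1,r_2)$, and $r<r_1+r_2-d'/2$. Then, for $\theta\ge0$,
\begin{equation}\label{prod}
\norm{fg}_{H^{r+\theta}}\les\norm{f}_{H^{r_1+\theta}}\norm{g}_{H^{r_2}}+\norm{f}_{H^{r_1}}\norm{g}_{H^{r_2+\theta}} .
\end{equation}
With $\theta=s-m$, this turns a product estimate at level $m$ into one at level $s$ that is linear in the high norms. Smooth functions of an element of $H^r$, $r>d'/2$, obey the analogous Moser estimate and are locally Lipschitz in $H^r$. The assumption $m>d/2+1$ gives
\begin{equation}\label{mult}
\begin{aligned}
H^{m-1}(\Om)\cdot H^r(\Om)&\subset H^r(\Om),&&|r|\le m-1,\\
H^{m-3/2}(\Ga_1)\cdot H^r(\Ga_1)&\subset H^r(\Ga_1),&&|r|\le m-3/2,\\
H^{m-2}(\Ga_1)\cdot H^{m-2}(\Ga_1)&\subset H^{m-5/2}(\Ga_1).
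\end{aligned}
\end{equation}
Note also that $m>2$. We recall that composition with a diffeomorphism of class $H^\rho$, $\rho>d/2+1$, or with its inverse, is bounded on $H^r$ for $0\le r\le\rho$ and is jointly continuous \cite{BB,IKT}.

Next we parametrize $\Om_h$. Choose $\chi\in C_c^\infty(-b,b)$ with $\chi(0)=1$ and $b_1\max|\chi'|<1$, and set
\[
Eh(\cdot,y)=\chi(y)\,e^{-(\ep y\Lambda)^2}h .
\]
Then $E$ maps $H^r(\Ga_1)$ to $H^{r+1/2}$ of the collar. For $h\in\cO$ we have $\pa_yEh=\chi'h+O(\ep M)$ in $L^\infty$, and we fix $\ep$ so that $1+\pa_yEh\gtrsim1$. Let $\Phi=\Phi_h$ be the diffeomorphism of $\cM$ given by $(x,y)\mapsto(x,y+Eh)$ in the collar and by the identity elsewhere. It maps $\Om$ onto $\Om_h$. With $\nabla\Phi$ the Jacobian matrix, set
\[
a=\det(\nabla\Phi)\,(\nabla\Phi)^{-1}(\nabla\Phi)^{-T}.
\]
The Laplacian on $\Om_h$ corresponds to $\dive(a\nabla\,\cdot)$ on $\Om$, and
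\begin{equation}\label{acond}
a=a^T,\qquad a\gtrsim I,\qquad\norm{a}_{m+1/2}\les1 .
\end{equation}
Thus the coefficients have half a derivative more than the velocity. For this reason the elliptic estimates below hold at level $s$ with constants that depend only on the low norms.

\begin{lemma}\label{L:ell}
Let $a$ be any matrix satisfying \eqref{acond}, and let $0\le r\le m+1/2$. Consider
\[
\dive(a\nabla\phi+\Theta)=\mu\ \text{ in }\Om,\qquad(a\nabla\phi+\Theta)\cdot\nu=g_0\ \text{ on }\Ga_0,
\]
where $\mu=0$ if $r\le1/2$. On $\Ga_1$ impose either $\phi=g$, or $(a\nabla\phi+\Theta)\cdot\nu=g_1$ together with the compatibility condition and $\int_\Om\phi=0$. There is a unique solution, and
\[
\norm{\phi}_{r+1}+|(a\nabla\phi+\Theta)\cdot\nu|_{r-1/2}\les\norm{\Theta}_r+\norm{\mu}_{r-1}+\norm{g_0}_{H^{r-1/2}(\Ga_0)}+\big(|g|_{r+1/2}\ \text{or}\ |g_1|_{r-1/2}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:ell}]
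We write $\mu$ as a divergence, subtract an extension of $g$, and absorb the flux data using the gradient of a harmonic function. This reduces matters to the case where only $\Theta$ is nonzero. The case $r=0$ is the Lax--Milgram lemma. The case $r=1$ is the classical $H^2$ estimate, since $a$ is Lipschitz. Interpolation gives $0\le r\le1$.

Let $r>1$, and assume the result for $r-1$. If $Y$ is a smooth field tangent to $\pa\Om$, then $Y\cdot\nabla\phi$ solves a problem of the same form. The new source is a combination, with smooth coefficients, of $\Theta$, $\nabla\Theta$, $a\nabla\phi$, and $\nabla a\nabla\phi$. It lies in $H^{r-1}$, because $\nabla a\in H^{m-1/2}$ is a multiplier of that space. Hence $Y\cdot\nabla\phi\in H^r$, and the equation supplies the second normal derivative.
\end{proof}

For $g$ on $\Ga_1$, let $\phi_g$ be the solution with Dirichlet datum $g$ and all other data zero. Define
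\[
G_0g=a\nabla\phi_g\cdot\nu|_{\Ga_1},\qquad G=G_0+\Pi .
\]
We also consider operators on $\Ga_1$ of the form
\begin{equation}\label{Lcond}
L=-\dive(\ell\,\nabla\,\cdot)+c,\qquad\ell=\ell^T\gtrsim I,\quad c\gtrsim1,\quad|\ell|_m+|c|_{m-1}\les1 .
\end{equation}

\begin{lemma}\label{L:GL}
The operators $G$ and $L$ are symmetric, with $\langle Gg,g\rangle\sim|g|_{1/2}^2$ and $\langle Lg,g\rangle\sim|g|_1^2$. The following hold with uniform bounds.
\begin{enumerate}
\item[(i)] $G\colon H^r\to H^{r-1}$ is an isomorphism for $-m\le r\le m+1$.
\item[(ii)] $L\colon H^r\to H^{r-2}$ is an isomorphism for $0\le r\le m+1$.
\item[(iii)] If $G'$ corresponds to $a'$, then $|(G-G')g|_{r-1}\les\norm{a-a'}_{m-1}|g|_r$ for $1/2\le r\le m-1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:GL}]
Symmetry and coercivity follow from $\langle G_0g,g'\rangle=\int_\Om a\nabla\phi_g\cdot\nabla\phi_{g'}$ and the connectedness of $\Om$. For $r\ge1/2$, part (i) is Lemma~\ref{L:ell} for the Dirichlet and Neumann problems. For $r\ge1$, part (ii) follows from the proof of that lemma, since $c$ is a multiplier of $H^{r-2}$. The remaining values of $r$ follow by duality. For (iii), the difference $\psi=\phi_g-\phi_g'$ vanishes on $\Ga_1$ and solves $\dive(a\nabla\psi+(a-a')\nabla\phi_g')=0$. Its flux is zero on $\Ga_0$ and equals $(G-G')g$ on $\Ga_1$. We apply Lemma~\ref{L:ell} at level $r-1/2$, together with \eqref{mult}.
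\end{proof}

We turn to the curvature. Let $N$ be the Euclidean gradient of the function $y-h(x)$, evaluated on $\Ga_h$. By the normalization of the collar and the coarea formula,
\begin{equation}\label{NdS}
n\,dS_{\Ga_h}=N\,dS .
\end{equation}
Thus the area of $\Ga_h$ is $\int_{\Ga_1}A(x,h,\nabla h)\,dS$, where $A(x,y,\xi)$ is the Euclidean length of the covector $dy-\xi$. The function $A$ is smooth and $A_{\xi\xi}$ is positive definite. The first variation formula and \eqref{NdS} show that the mean curvature of $\Ga_h$ is
\[
\kappa(h)=-\dive A_\xi(x,h,\nabla h)+A_y(x,h,\nabla h).
\]
Set $K(h)=\kappa(h)+\lambda h$. Its derivative $L(h)=K'(h)$ has the form \eqref{Lcond}, with
\[
\ell=A_{\xi\xi},\qquad c=\lambda+A_{yy}-\dive A_{\xi y}.
\]
Since $H^{m-1}(\Ga_1)\subset L^\infty$, we can fix $\lambda$ so that $c\ge1$ on $\cO$. For $h,h'\in\cO$ we have
\begin{equation}\label{Lbar}
K(h)-K(h')=\bar L(h-h'),\qquad\bar L=\int_0^1L\big(h'+\tau(h-h')\big)\,d\tau,
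\end{equation}
and $\bar L$ also satisfies \eqref{Lcond}.

\begin{lemma}\label{L:K}
The map $K$ is a diffeomorphism of $\cO$ onto an open subset of $H^{m-1}$. If $h\in\cO$ and $K(h)\in H^{s-1}$, then $h\in H^{s+1}$ and $1+|h|_{s+1}\sim1+|K(h)|_{s-1}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:K}]
The map is injective by \eqref{Lbar}, and it is a local diffeomorphism by Lemma~\ref{L:GL}(ii). For a smooth field $Y$ on $\Ga_1$, the difference $L(h)(Y\cdot\nabla h)-Y\cdot\nabla K(h)$ is a smooth function of $(x,h,\nabla h,\nabla^2h)$. It is therefore bounded in $H^{m-1}\subset H^{s-2}$, and Lemma~\ref{L:GL}(ii) gives $|Y\cdot\nabla h|_s\les1+|K(h)|_{s-1}$. The converse is the Moser estimate.
\end{proof}

Finally, let $\PP$ be the orthogonal projection in $L^2(\Om)$ onto the complement of the gradients. We write $(\curl w)_{ij}=\pa_iw_j-\pa_jw_i$ and $(\iota_V\omega)_j=V^i\omega_{ij}$. As $\Om$ is smooth, $\PP$ is bounded on $H^r$ for $r\ge0$, and the classical div-curl estimate holds (cf.~\cite{BB,ChS}):
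\begin{equation}\label{divcurl}
\norm{w}_r\les\norm{\curl w}_{r-1}+\norm{w}_0,\qquad w=\PP w,\quad r\ge1 .
\end{equation}

\section{The system on a fixed domain and pressure estimates}\label{s:pressure}

Our unknown is a triple
\[
U=(h,f,w)\in X^r:=H^{r+1}(\Ga_1)\times H^{r-1/2}(\Ga_1)\times\PP H^r(\Om),\qquad h\in\cO,
\]
where $f$ stands for $\pa_th$. The low norm is $\norm{U}_{X^m}$ and the high norm is $\norm{U}_{X^s}$. We now attach several quantities to $U$.

Let $\alpha=w+\nabla\phi$, where $\phi$ is determined by
\begin{equation}\label{alpha}
\dive(a\alpha)=0\ \text{ in }\Om,\qquad a\alpha\cdot\nu=f-\Pi f\ \text{ on }\Ga_1,\qquad a\alpha\cdot\nu=0\ \text{ on }\Ga_0 .
\end{equation}
Set $v=(\nabla\Phi)^{-T}\alpha$ and $u=v\circ\Phi^{-1}$. By the Piola identity and \eqref{NdS}, $u$ is divergence-free in $\Om_h$, tangent to $\Ga_0$, and $v\cdot N=f-\Pi f$ on $\Ga_1$. Conversely, every divergence-free field tangent to $\Ga_0$ arises from exactly one $U$ with $\Pi f=0$, namely $f=v\cdot N$ and $w=\PP((\nabla\Phi)^Tv)$.

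With $\Phi_h'$ the derivative of $\Phi_h$ in $h$, define
\[
V=(\nabla\Phi)^{-1}\big(v-\Phi_h'(f-\Pi f)\big),\qquad D=\pa_t+V\cdot\nabla .
\]
On $\Ga_1$ we have $\Phi_h'g=g\,\pa_y\Psi$ and $N\cdot\pa_y\Psi=1$. Hence $V$ is tangent to $\pa\Om$, and $D$ also acts on functions on $\Ga_1$. In local coordinates $x^i$ on $\Ga_1$, extended to the collar,
\begin{equation}\label{Vbry}
V^i=v\cdot(\nabla x^i)\circ\Phi\qquad\text{on }\Ga_1 .
\end{equation}

Let $\pi$ solve
\[
-\Delta\pi=\pa_iu_j\pa_ju_i\ \text{ in }\Om_h,\qquad\pi=0\ \text{ on }\Ga_h,\qquad\pa_\nu\pi=u_iu_j\pa_i\nu_j\ \text{ on }\Ga_0,
\]
and set $p=\pi+\phi_{\kappa(h)}\circ\Phi^{-1}$. Then $N\cdot\nabla p=N\cdot\nabla\pi+G_0\kappa(h)$ on the free boundary.

To find the equation for $h$, consider a path $U(t)$ with $\pa_th=f$ and $\Pi f=0$. Then $D\Phi=v$, and $Dv$ is the pullback of the acceleration $\pa_tu+u\cdot\nabla u$. We apply $D$ to $f=v\cdot N$, where $N=\nabla y-\pa_ih\,\nabla x^i$, and use \eqref{Vbry}. This gives
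\begin{equation}\label{kin}
\cP h:=\pa_t^2h+2V\cdot\nabla\pa_th+\nabla^2h(V,V)=N\cdot Dv+Q .
\end{equation}
Here $Q$ collects the terms in which $D$ falls on $\nabla y$ or $\nabla x^i$, along with the Christoffel symbols of $\Ga_1$. It is a quadratic form in $v$ whose coefficients are smooth functions of $(x,h,\nabla h)$. Now put
\begin{gather*}
k=K(h),\qquad F_0=Q-N\cdot\nabla\pi,\qquad\gamma=\Pi\big(2V\cdot\nabla f+\nabla^2h(V,V)-F_0\big),\\
F=F_0+\gamma+\Pi k+\lambda G_0h .
\end{gather*}
The system we shall solve is
\begin{equation}\label{S}
\pa_th=f,\qquad\cP h+Gk=F,\qquad\pa_tw+\PP(\iota_V\curl w)=0 .
\end{equation}
The middle equation is the same as $\cP h+G_0\kappa(h)=F_0+\gamma$. The constant $\gamma$ is chosen so that it implies $\pa_t\Pi f=0$.

\begin{proposition}\label{P:press}
For $r\in\{m,s\}$,
\begin{equation}\label{tame}
\norm{v}_r+\norm{V}_r+\norm{\pi\circ\Phi}_{r+1}+\norm{p\circ\Phi}_{r-1/2}+|F|_{r-1/2}\les1+\norm{U}_{X^r},
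\end{equation}
and these quantities are continuous functions of $U\in X^r$ in the indicated norms. If $\de$ denotes the difference of the quantities attached to two states $U$ and $U'$, then
\begin{equation}\label{lip}
\norm{\de a}_{m-1}+\norm{\de v}_{m-3/2}+\norm{\de V}_{m-3/2}+|\de F|_{m-2}\les\norm{\de U}_{X^{m-3/2}} .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:press}]
The matrices $(\nabla\Phi)^{\pm1}$ and $a$ are bounded in $H^{m+1/2}\subset H^r$. Lemma~\ref{L:ell} with $\Theta=aw$ therefore bounds $v$ and $V$. The function $\pi\circ\Phi$ solves the problem of that lemma with
\[
\mu=-\det(\nabla\Phi)\operatorname{tr}\big((\nabla v\,(\nabla\Phi)^{-1})^2\big),\qquad g_0=v_iv_j\pa_i\nu_j,\qquad g=0 .
\]
By \eqref{prod}, the norms of $\mu$ in $H^{r-1}$ and of $g_0$ in $H^{r-1/2}$ are $\les1+\norm{U}_{X^r}$. This bounds $\pi$ and its flux $N\cdot\nabla\pi$. The bound on $p$ follows from $|\kappa(h)|_{r-1}\les1+|h|_{r+1}$. The bound on $F$ follows from \eqref{prod} and $|G_0h|_m\les1$.

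For \eqref{lip}, note that $\norm{\de\Phi}_m\les|\de h|_{m-1/2}$, which gives the bound on $\de a$. Subtracting the equations \eqref{alpha}, we find that $\de\phi$ solves the Neumann problem with $\Theta=a\,\de w+\de a\,\alpha'$ and $g_1=\de f-\Pi\de f$. Lemma~\ref{L:ell} at level $m-3/2$ bounds $\de v$ and $\de V$ in $H^{m-3/2}$. Since $m>2$, it also bounds their traces in $H^{m-2}$.

By \eqref{mult}, $\de\mu$ is then controlled in $H^{m-5/2}(\Om)$, and $\de g_0$ and $\de Q$ are controlled in $H^{m-2}$ of the boundary. We apply Lemma~\ref{L:ell} at level $m-3/2>1/2$, with $\Theta=\de a\,\nabla(\pi'\circ\Phi_{h'})$, to control $\de(N\cdot\nabla\pi)$ in $H^{m-2}$. The remaining terms of $F$ are handled by \eqref{prod}, \eqref{Lbar}, and Lemma~\ref{L:GL}. The same subtraction, carried out in the norms of \eqref{tame}, gives the continuity.
\end{proof}

We call a path $U$ on $[0,T]$ \emph{admissible} if
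\[
U\in L^\infty X^s,\qquad\pa_tU\in L^\infty X^{s-3/2},\qquad\pa_th=f,\qquad h(t)\in\cO\ \text{ for all }t .
\]
Such a path is continuous in $X^m$. By \eqref{lip} at level $s$, we have $\pa_tv,\pa_tV\in L^\infty H^{s-3/2}(\Om)$. These functions have traces on $\pa\Om$, so the computation \eqref{kin} is justified.

\begin{proposition}\label{P:equiv}
An admissible path with $\Pi f(0)=0$ solves \eqref{S} if and only if $(h,u,p)$ solves \eqref{euler}. Every $H^s$ solution with $h(t)\in\cO$ arises from such a path.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:equiv}]
In either case $\Pi f=0$ for all $t$, and the kinematic condition is $\pa_th=f$. Applying $D$ to $\alpha=(\nabla\Phi)^Tv$ and using $D\Phi=v$, we get
\[
(\nabla\Phi)^TDv=\pa_t\alpha+\iota_V\curl\alpha+\nabla\big(\alpha\cdot V-\tfrac12|v|^2\big).
\]
Thus the last equation of \eqref{S} holds if and only if $\pa_tu+u\cdot\nabla u=-\nabla\tilde p$ for some $\tilde p$. Assume that it does. Taking the divergence, and the normal component on $\Ga_0$, shows that $p-\tilde p$ is harmonic with zero normal derivative on $\Ga_0$. By \eqref{kin},
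\[
\cP h+G_0\kappa(h)-F_0=N\cdot\nabla(p-\tilde p).
\]
The right side has mean zero and the left side has mean $\gamma$, so $\gamma=0$. Hence the middle equation of \eqref{S} holds if and only if $p-\tilde p$ is constant in space. This proves the equivalence.

For an $H^s$ solution we have $U\in CX^s$, and the momentum equation gives $\pa_tv\in L^\infty H^{s-3/2}$. Differentiating $f=v\cdot N$ and $w=\PP((\nabla\Phi)^Tv)$ in time shows that $U$ is admissible.
\end{proof}

For a solution, $\pa_tv=-V\cdot\nabla v-(\nabla p)\circ\Phi$. Together with \eqref{Vbry} and \eqref{tame}, this gives
\begin{equation}\label{Vt}
|\pa_tV|_{r-2}\les1+\norm{U}_{X^r},\qquad r\in\{m,s\}.
\end{equation}

\section{Energy estimates on the linear surface system}\label{s:linear}

In this section $a$, $L$, and $V$ are arbitrary time-dependent coefficients, and $V$ is only a vector field on $\Ga_1$. We assume \eqref{acond}, \eqref{Lcond}, and
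\begin{equation}\label{coef}
\begin{aligned}
\norm{\pa_ta}_{m-1}+|\pa_t\ell|_{m-3/2}+|\pa_tc|_{m-5/2}+|V|_{m-1/2}&\les1,\\
|\pa_t\ell|_{s-3/2}+|\pa_tc|_{s-5/2}+|V|_{s-1/2}&\les\cN(t),
\end{aligned}
\end{equation}
where $\cN\ge1$ is bounded and nondecreasing. For $W=(k,z)$ set
\[
Z^\rho=H^{\rho-1}(\Ga_1)\times H^{\rho-1/2}(\Ga_1),\qquad\cA W=(Lz,-Gk).
\]
By Lemma~\ref{L:GL}, $\cA\colon Z^\rho\to Z^{\rho-3/2}$ is an isomorphism for $3/2\le\rho\le s$. Let $\cZ$ be the class of $W\in L^\infty Z^s$ with $\pa_tW\in L^\infty Z^{s-3/2}$. The next statement is the main estimate of the paper.

\begin{proposition}\label{P:lin}
Every $W\in\cZ$ satisfies
\begin{equation}\label{linlow}
\norm{W(t)}_{Z^{m-3/2}}\les\norm{W(0)}_{Z^{m-3/2}}+\int_0^t\norm{(D-\cA)W}_{Z^{m-3/2}} .
\end{equation}
For $W_0\in Z^s$ and $\mathcal R\in L^\infty Z^s$, there is a unique $W\in\cZ$ with $(D-\cA)W=\mathcal R$ and $W(0)=W_0$. It satisfies
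\begin{equation}\label{linhigh}
\norm{W(t)}_{Z^s}\les\norm{W_0}_{Z^s}+\int_0^t\big(\norm{\mathcal R}_{Z^s}+\cN\norm{W}_{Z^m}\big).
\end{equation}
\end{proposition}

We first need commutator estimates. Let $D^\dagger g=\pa_tg+\dive(Vg)$, so that
\begin{equation}\label{leib}
\frac{d}{dt}\langle g_1,g_2\rangle=\langle D^\dagger g_1,g_2\rangle+\langle g_1,Dg_2\rangle .
\end{equation}
Define $\dot L=D^\dagger L-LD$ and $\dot G=D^\dagger G-GD$. Then $[D,L]=\dot L-(\dive V)L$ and $[D,G]=\dot G-(\dive V)G$.

\begin{lemma}\label{L:comm}
We have $|\dot Lz|_{-1}\les|z|_1$, as well as
\begin{align}
|\dot Gk|_{r-1}+|[D,G]k|_{r-1}&\les|k|_r,\qquad1/2\le r\le m-1/2,\label{cG}\\
|[D,L]z|_{r-2}&\les|z|_r,\qquad\max(1,7/2-m)\le r\le m-1/2,\label{cL}\\
|[D,L]z|_{s-5/2}&\les|z|_{s-1/2}+\cN|z|_{m-1/2}.\label{cLs}
\end{align}
The last two bounds also hold separately for $\pa_tL$ and for $[V\cdot\nabla,L]$.
\end{lemma}

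\begin{proof}[Proof of Lemma~\ref{L:comm}]
By density we may assume that everything is smooth. Extend $V$ to a field on $\Om$ that is tangent to $\Ga_1$, vanishes near $\Ga_0$, and is bounded in $H^m$. We differentiate $\langle G_0k,g\rangle=\int_\Om a\nabla\phi_k\cdot\nabla\phi_g$ in time. On the right, the terms containing $D\phi_k$ and $D\phi_g$ equal $\langle Dk,G_0g\rangle$ and $\langle G_0k,Dg\rangle$. Comparing with \eqref{leib}, we obtain
\[
\langle(D^\dagger G_0-G_0D)k,g\rangle=\int_\Om\dot a\nabla\phi_k\cdot\nabla\phi_g,\qquad\dot a^{ij}=Da^{ij}+a^{ij}\dive V-a^{il}\pa_lV^j-a^{lj}\pa_lV^i,
\]
where $\norm{\dot a}_{m-1}\les1$.

Let $\psi$ solve the problem of Lemma~\ref{L:ell} with $\Theta=\dot a\nabla\phi_k$, zero Dirichlet datum, and all other data zero. Then $\int_\Om a\nabla\psi\cdot\nabla\phi_g=0$. It follows that $(D^\dagger G_0-G_0D)k$ is the flux $(a\nabla\psi+\Theta)\cdot\nu$ on $\Ga_1$. By \eqref{mult}, $\norm{\Theta}_{r-1/2}\les|k|_r$ for $r$ as in \eqref{cG}, so the flux is bounded in $H^{r-1}$. Moreover,
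\[
(D^\dagger\Pi-\Pi D)k=(\dive V)\Pi k+\Pi(k\dive V),
\]
and $\dive V$ is a multiplier of $H^{r-1}$. This proves \eqref{cG}.

The same computation on $\Ga_1$ gives $\dot L=-\dive(\dot\ell\,\nabla\,\cdot)+\dot c$. Here $\dot\ell$ is defined like $\dot a$, with covariant derivatives, and $\dot c=\pa_tc+\dive(cV)$. We have
\[
|\dot\ell|_{m-3/2}+|\dot c|_{m-5/2}\les1,\qquad|\dot\ell|_{s-3/2}+|\dot c|_{s-5/2}\les\cN .
\]
By \eqref{prod}, $\dot L$ maps $H^r$ to $H^{r-2}$ for $1\le r\le m-1/2$. The condition $r\ge7/2-m$ makes $\dive V$ a multiplier of $H^{r-2}$, and \eqref{cL} follows. Using \eqref{prod} with $\theta=s-m$ in the case $r=m-1/2$ gives \eqref{cLs}. For the last assertion, take $V=0$ or take the coefficients of $L$ independent of time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lin}]
In Steps 1--3 the coefficients are smooth in space and time. The constants in $\les$ depend only on the bounds assumed above.

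\emph{Step 1: the energy.} Consider first the system
\begin{equation}\label{ham}
D^\dagger k=Lz+R_1,\qquad Dz=-Gk+R_2 .
\end{equation}
By \eqref{leib} and symmetry,
\[
\frac{d}{dt}\big(\langle Gk,k\rangle+\langle Lz,z\rangle\big)=\langle\dot Gk,k\rangle+\langle\dot Lz,z\rangle+2\langle Gk,Dk\rangle+2\langle Lz,Dz\rangle .
\]
In the last two terms the products $\langle Gk,Lz\rangle$ cancel, leaving $2\langle Gk,R_1-k\dive V\rangle+2\langle Lz,R_2\rangle$. As $\dive V$ is a multiplier of $H^{1/2}$, Lemma~\ref{L:comm} gives the energy estimate in $Z^{3/2}$, in both directions of time. Furthermore, \eqref{leib} shows that the form
\[
\beta(W,W')=\langle k,z'\rangle-\langle k',z\rangle
\]
is conserved for pairs of homogeneous solutions. In other words, the operator in \eqref{ham} is skew-adjoint with respect to $\beta$.

For smooth coefficients, $G$ and $L$ are invertible classical elliptic pseudodifferential operators that depend smoothly on $t$. Applying the energy estimate to $\cA^jW$ gives a~priori estimates in $Z^{3/2+3j/2}$ for all $j\in\mathbb Z$, with constants depending on higher norms of the coefficients. The usual duality argument \cite[Section~23.1]{Ho} then shows that \eqref{ham} has a unique smooth solution for smooth data.

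\emph{Step 2: duality and interpolation.} Let $S(t,\tau)$ be the solution operator of \eqref{ham}. Its norm on $Z^{3/2}=H^{1/2}\times H^1$ is $\les1$. The form $\beta$ puts this space in duality with $Z^0=H^{-1}\times H^{-1/2}$, and
\[
\beta(S(t,\tau)W,W')=\beta(W,S(\tau,t)W').
\]
Thus the norm of $S(t,\tau)$ on $Z^0$ is $\les1$. By interpolation, the same holds on $Z^\rho$ for $0\le\rho\le3/2$.

The system $(D-\cA)W=\mathcal R$ differs from \eqref{ham} by the term $k\dive V$. This term is bounded on $Z^\rho$ when $|\rho-1|\le m-3/2$. Duhamel's formula and Gronwall's inequality therefore give smooth solutions, and the estimate
\begin{equation}\label{rho}
\norm{W(t)}_{Z^\rho}\les\norm{W(0)}_{Z^\rho}+\int_0^t\norm{(D-\cA)W}_{Z^\rho}
\end{equation}
for $\rho_0\le\rho\le3/2$, where $\rho_0=\max(0,5/2-m)$.

\emph{Step 3: commuting with the generator.} We claim that \eqref{rho} holds for $\rho_0\le\rho\le m-1$. There is nothing to prove if $m\le5/2$. Otherwise $\rho_0=0$, and we argue by induction in steps of $3/2$. We have
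\begin{equation}\label{gen}
(D-\cA)\cA W=\cA(D-\cA)W+[D,\cA]W .
\end{equation}
For $3/2<\rho\le m-1$, the commutator maps $Z^\rho$ to $Z^{\rho-3/2}$ by \eqref{cG} and \eqref{cL}. So \eqref{rho} for $\cA W$ at level $\rho-3/2$, with Gronwall's inequality, gives \eqref{rho} for $W$ at level $\rho$. The claim follows.

Since $m>2$, we have $\rho_0<m-3/2<s-3/2\le m-1$. In particular \eqref{linlow} holds. By \eqref{cG} and \eqref{cLs},
\[
\norm{[D,\cA]W}_{Z^{s-3/2}}\les\norm{W}_{Z^s}+\cN\norm{W}_{Z^m}.
\]
Applying \eqref{rho} to $\cA W$ at level $s-3/2$, and using \eqref{gen} and Gronwall's inequality, we obtain \eqref{linhigh}.

\emph{Step 4: rough coefficients.} For $t<0$ extend $a,\ell,c$ by their initial values and $V$ by zero. Mollify in space and time, using only earlier times. The assumptions hold uniformly for the mollified coefficients. By \eqref{prod} and Lemma~\ref{L:GL}(iii), the operators $V_\ep\cdot\nabla-\cA_\ep$ converge to $V\cdot\nabla-\cA$ in $L^1_t$, in the norm of operators from $Z^m$ to $Z^{m-3/2}$. For each $\ep$, the bound \eqref{linlow} extends to $W\in\cZ$ by density. Letting $\ep\to0$ proves \eqref{linlow}, and hence uniqueness.

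For existence, mollify $W_0$ and $\mathcal R$ as well. By \eqref{linhigh} and the equation, the smooth solutions are bounded in $\cZ$. A subsequence converges in $CZ^m$, and the limit is a solution in $\cZ$ that satisfies \eqref{linhigh}.
\end{proof}

\section{Div-curl estimates}\label{s:curl}

In this section we solve the last equation of \eqref{S} for a given field $V$.

\begin{lemma}\label{L:w}
Let $V$ be a field on $\Om$, tangent to $\pa\Om$, with $\norm{V}_m\les1$ and $\norm{V}_s\les\cN(t)$. For $w_0\in\PP H^s$, the equation $\pa_tw+\PP(\iota_V\curl w)=0$ has a unique solution $w\in L^\infty\PP H^s$ with $w(0)=w_0$, and
\begin{equation}\label{whigh}
\norm{w(t)}_s\les\norm{w_0}_s+\int_0^t\cN\norm{w}_m .
\end{equation}
Moreover, the solution operator has norm $\les1$ on $\PP H^r$ for $0\le r\le m$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:w}]
Since $\dive w=0$ and both $w$ and $V$ are tangent to $\pa\Om$, integration by parts gives
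\[
\int_\Om w\cdot\iota_V\curl w=\int_\Om\Big(w_iw_j\pa_jV^i-\tfrac12|w|^2\dive V\Big).
\]
This yields the $L^2$ bound and uniqueness in $L^\infty H^1$. For existence, solve
\[
D\omega_{ij}=-\omega_{lj}\pa_iV^l-\omega_{il}\pa_jV^l,\qquad\omega(0)=\curl w_0 .
\]
The flow of $V$ preserves $\Om$. After extension to $\cM$, the standard transport estimate \cite[Section~3.2]{BCD} shows that the solution operator of $D$ has norm $\les1$ on $H^\rho(\Om)$ for $0\le\rho\le m$. With \eqref{prod} and Gronwall's inequality, we get
\[
\norm{\omega(t)}_{m-1}\les\norm{\omega(0)}_{m-1},\qquad\norm{\omega(t)}_{s-1}\les\norm{\omega(0)}_{s-1}+\int_0^t\cN\norm{\omega}_{m-1}.
\]
As a two-form, $\omega(t)$ is the push-forward of $\omega(0)$ by the flow. It is therefore closed, and the equation reads $\pa_t\omega+\curl(\iota_V\omega)=0$. Thus $w=w_0-\int_0^t\PP(\iota_V\omega)$ satisfies $\curl w=\omega$ and solves the problem. Now \eqref{divcurl} gives \eqref{whigh} and the case $r=m$. The other values of $r$ follow by interpolation.
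\end{proof}

\section{Closing the estimates}\label{s:close}

Let $U$ be an admissible path, and set $\cN(t)=1+\sup_{[0,t]}\norm{U}_{X^s}$. By \eqref{prod} and \eqref{tame}, the coefficients $a$, $L=L(h)$, and $V$ satisfy \eqref{coef}. Since $k=K(h)$, we have $\pa_tk=Lf$. Define
\begin{equation}\label{z}
z=L^{-1}Dk=f+L^{-1}(V\cdot\nabla k),\qquad W=(k,z).
\end{equation}
The term $V\cdot\nabla k$ is bounded in $H^{m-2}\subset H^{s-5/2}$. Hence, by Lemma~\ref{L:K},
\begin{equation}\label{equiv}
\norm{W}_{Z^m}\les1,\qquad1+\norm{W}_{Z^s}\sim1+|h|_{s+1}+|f|_{s-1/2}.
\end{equation}
Differentiating \eqref{z} in time shows that $W\in\cZ$.

\begin{lemma}\label{L:z}
For every admissible path,
\[
Dz=\cP h+L^{-1}\big(R_0+\pa_tV\cdot\nabla k\big).
\]
Here $R_0\in H^{m-5/2}$ is a continuous function of $U\in X^m$ that involves only $h$, $f$, and $V|_{\Ga_1}$. It satisfies $|R_0|_{s-5/2}\les\cN$.
\end{lemma}

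\begin{proof}[Proof of Lemma~\ref{L:z}]
The following identities hold in $H^{m-4}$, where all products are defined by \eqref{prod} because $m>2$. We have $LDz=D^2k-[D,L]z$ and
\[
D^2k=\pa_t(Lf)+2V\cdot\nabla(Lf)+(V\cdot\nabla)^2k+\pa_tV\cdot\nabla k .
\]
Since $L$ is injective on $L^2$, the asserted identity holds with
\[
R_0=(\pa_tL)f+2[V\cdot\nabla,L]f-[D,L]z+\Big\{(V\cdot\nabla)^2k-L\big(\nabla^2h(V,V)\big)\Big\}.
\]
The first three terms are $\les\cN$ in $H^{s-5/2}$ by Lemma~\ref{L:comm}.

In local coordinates, write $\nabla^2h(V,V)=V^iV^j\pa_{ij}h+e$, where $e$ contains the Christoffel symbols. Then $|e|_{s-1/2}\les\cN$, and the expression in braces equals
\[
V^i\pa_iV^j\,\pa_jk+V^iV^j\big(\pa_{ij}k-L\pa_{ij}h\big)-[L,V^iV^j]\pa_{ij}h-Le .
\]
The first term is bounded in $H^{m-2}\subset H^{s-5/2}$ by \eqref{mult}. Next, $K(h)$ is affine in $\pa^2h$ and $L$ is its linearization. Thus $\pa_{ij}k-L\pa_{ij}h$ is a sum of smooth functions of $(x,h,\pa h,\pa^2h)$, each multiplied by at most one factor $\pa^3h$. So the second term is also bounded in $H^{m-2}$. For the third term we use
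\[
[L,\mu]g=-\dive(g\,\ell\nabla\mu)-\ell\nabla\mu\cdot\nabla g,\qquad\mu=V^iV^j,\quad g=\pa_{ij}h .
\]
Here $|\nabla\mu|_{s-3/2}\les\cN$, and $g\ell\in H^{m-1}$ is a multiplier of $H^{s-3/2}$, while $\ell\nabla\mu\cdot\nabla g$ is bounded in $H^{m-2}$. Finally, $|Le|_{s-5/2}\les\cN$. The same formulas at level $m$ give the continuity.
\end{proof}

Consequently, the middle equation of \eqref{S} is equivalent to
\begin{equation}\label{Weq}
(D-\cA)W=(0,R),\qquad R=F+L^{-1}\big(R_0+\pa_tV\cdot\nabla k\big).
\end{equation}
From now on, an \emph{admissible solution} is an admissible path that solves \eqref{S} with $\Pi f=0$.

\begin{proposition}\label{P:apriori}
Admissible solutions $U$ and $U'$ satisfy
\begin{align}
\norm{U(t)}_{X^s}&\les1+\norm{U(0)}_{X^s},\label{high}\\
\norm{U(t)-U'(t)}_{X^{m-3/2}}&\les\norm{U(0)-U'(0)}_{X^{m-3/2}} .\label{diff}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:apriori}]
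By \eqref{Vt}, \eqref{prod}, and the last line of \eqref{mult},
\[
|\pa_tV\cdot\nabla k|_{s-5/2}\les|\pa_tV|_{s-2}|k|_{m-1}+|\pa_tV|_{m-2}|k|_{s-1}\les\cN .
\]
With \eqref{tame} and Lemma~\ref{L:z}, this gives $|R|_{s-1/2}\les\cN$. Now \eqref{linhigh}, \eqref{whigh}, and \eqref{equiv} yield $\cN(t)\les\cN(0)+\int_0^t\cN$, which proves \eqref{high}.

For \eqref{diff}, let $D$, $\cP$, and $G$ be attached to $U$, and let $\bar L$ be as in \eqref{Lbar}. The operator $\bar L$ satisfies \eqref{coef}. Set
\[
\de k=\bar L\,\de h,\qquad\zeta=D\,\de h=\de f+V\cdot\nabla\de h,\qquad\varrho=\norm{\de U}_{X^{m-3/2}} .
\]
Then $(\de k,\zeta)\in\cZ$. By Lemma~\ref{L:GL}(ii) and \eqref{mult},
\[
\varrho\sim\norm{(\de k,\zeta)}_{Z^{m-3/2}}+\norm{\de w}_{m-3/2}.
\]
The first equation is $D\,\de k-\bar L\zeta=[D,\bar L]\de h$, and the right side is $\les\varrho$ in $H^{m-5/2}$ by \eqref{cL}. For the second, we use $D^2=\cP+(\pa_tV+\nabla_VV)\cdot\nabla$ and subtract the middle equations of \eqref{S}:
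\begin{align*}
D\zeta+G\,\de k={}&\de F-(G-G')k'-2\,\de V\cdot\nabla f'-\nabla^2h'(\de V,V+V')\\
&+(\pa_tV+\nabla_VV)\cdot\nabla\de h .
\end{align*}
Each term on the right is $\les\varrho$ in $H^{m-2}$. For the first two this follows from \eqref{lip} and Lemma~\ref{L:GL}(iii). Each of the other three is the product of a factor in $H^{m-2}$ and a factor in $H^{m-3/2}$, by \eqref{lip} and \eqref{Vt}, so \eqref{mult} applies. Finally,
\[
\pa_t\de w+\PP(\iota_V\curl\de w)=-\PP(\iota_{\de V}\curl w'),
\]
and the right side is $\les\varrho$ in $H^{m-3/2}(\Om)$ by \eqref{mult} and \eqref{lip}. We apply \eqref{linlow} with $\bar L$ in place of $L$, and Lemma~\ref{L:w} with Duhamel's formula. This gives $\varrho(t)\les\varrho(0)+\int_0^t\varrho$, and \eqref{diff} follows.
\end{proof}

\section{Construction of solutions}\label{s:exist}

\begin{proposition}\label{P:exist}
Let $\mathcal B\subset X^s$ be a bounded set of data $U_0=(h_0,f_0,w_0)$ with $\Pi f_0=0$, whose first components lie in a compact subset of $\cO$. There exist $T,M_1>0$ such that each $U_0\in\mathcal B$ is the initial value of an admissible solution on $[0,T]$ with $\norm{U}_{X^s}\le M_1$.
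\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:exist}]
We choose $M_1$, then $M_2$, and then $T$. Let $\cK$ be the set of paths on $[0,T]$ with
\[
U(0)=U_0,\qquad\pa_th=f,\qquad\norm{U}_{L^\infty X^s}\le M_1,\qquad\norm{\pa_tU}_{L^\infty X^{s-3/2}}\le M_2 .
\]
This set is convex, and it is compact in $CX^m$. For large $M_1$ and $M_2$ it contains the path with $h=h_0+\Lambda^{-3/2}\sin(t\Lambda^{3/2})f_0$ and $w=w_0$. By interpolation, with $\vartheta=\frac23(s-m)$,
\[
\norm{U(t)-U_0}_{X^m}\le C(M_1,M_2)\,T^\vartheta .
\]
For small $T$, all paths in $\cK$ are therefore admissible, and their low norms are bounded independently of $M_1$ and $M_2$. Below, $C_1$ denotes constants that do not depend on $M_1$ and $M_2$.

\emph{Definition of the map.} Given $U\in\cK$, form $V$, $L$, $\cA$, $W$, and $R$ as in Section~\ref{s:close}. By \eqref{lip} at level $s$ we have $|\pa_tV|_{s-2}\le C(M_1)M_2$, and hence $|R|_{s-1/2}\le C(M_1,M_2)$. Let $\tilde W=(\tilde k,\tilde z)$ and $\tilde w$ solve the linear problems
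\begin{equation}\label{iter}
(D-\cA)\tilde W=(0,R),\quad\tilde W(0)=W(0),\qquad\pa_t\tilde w+\PP(\iota_V\curl\tilde w)=0,\quad\tilde w(0)=w_0 .
\end{equation}
For small $T$, Proposition~\ref{P:lin} and Lemma~\ref{L:w} give $\norm{\tilde W}_{Z^s}+\norm{\tilde w}_s\le C_1$. The equation for $\tilde k$ then gives $|\pa_t\tilde k|_{s-5/2}\le C_1$, so that $|\tilde k-K(h_0)|_{m-1}\le C_1T^\vartheta$. By Lemma~\ref{L:K} and the compactness assumption, $\tilde h=K^{-1}(\tilde k)\in\cO$ is defined for small $T$, and $|\tilde h|_{s+1}\le C_1$. By \eqref{Lbar}, $\tilde h$ is Lipschitz in time with values in $H^{s-1/2}$, and $\tilde f=\pa_t\tilde h$ satisfies
\begin{equation}\label{ftilde}
L(\tilde h)\tilde f=L\tilde z-V\cdot\nabla\tilde k .
\end{equation}
Thus $|\tilde f|_{s-1/2}\le C_1$, and $\tilde f(0)=f_0$ by \eqref{z}. Set $\tilde U=(\tilde h,\tilde f,\tilde w)$. We fix $M_1$ so large that $\norm{\tilde U}_{X^s}\le M_1$.

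\emph{The time derivative.} Clearly $|\pa_t\tilde h|_{s-1/2}+\norm{\pa_t\tilde w}_{s-3/2}\le C(M_1)$. We differentiate \eqref{ftilde} and substitute $\pa_t\tilde z$ from \eqref{iter} and $R$ from \eqref{Weq}:
\begin{align*}
L(\tilde h)\pa_t\tilde f={}&(\pa_tL)\tilde z-(\pa_tL(\tilde h))\tilde f-V\cdot\nabla\pa_t\tilde k+L\big(F-V\cdot\nabla\tilde z-G\tilde k\big)+R_0\\
&+\pa_tV\cdot\nabla(k-\tilde k).
\end{align*}
The terms on the first line are bounded in $H^{s-4}$ by $C(M_1)$. Only the last term depends on $M_2$. By \eqref{mult}, its norm in $H^{m-5/2}\subset H^{s-4}$ is at most
\[
C(M_1)M_2\,|k-\tilde k|_{m-1}\le C(M_1,M_2)\,T^\vartheta .
\]
Lemma~\ref{L:GL}(ii) with $r=s-2$ now gives $\norm{\pa_t\tilde U}_{X^{s-3/2}}\le C(M_1)+C(M_1,M_2)T^\vartheta$. We fix $M_2\ge C(M_1)+1$ and then take $T$ small. Then $\tilde U\in\cK$.

\emph{The fixed point.} Suppose that $U_j\to U$ in $\cK$, in the topology of $CX^m$. By Proposition~\ref{P:press} and Lemma~\ref{L:z}, the coefficients, $F$, and $R_0$ converge at level $m$. Also, $\pa_tV_j\rightharpoonup\pa_tV$ weakly-$*$ in $L^\infty H^{m-2}(\Ga_1)$, while $k_j\to k$ in $CH^{m-1}$. Hence $R_j\to R$ in distributions. Every limit point of the precompact sequence $(\tilde W_j,\tilde w_j)$ thus solves \eqref{iter}. By uniqueness for these linear problems, $\tilde U_j\to\tilde U$.

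Schauder's theorem provides $U\in\cK$ with $\tilde U=U$. Then $\tilde k=k$, and the first component of \eqref{iter} gives $\tilde z=L^{-1}Dk=z$. So \eqref{Weq} holds and $U$ solves \eqref{S}. Finally, $\Pi f$ is constant in time, and hence zero.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Choose $m$ with $\max(d/2+1,s-1/4)<m<s$, and set $s_0=m-3/2$ and $s_1=m+1/2$. The results above hold for both pairs $(m,s)$ and $(m,s_1)$.

\emph{Existence and uniqueness.} Take $M>M_0$ and $b_0<b_1<b$. The data \eqref{data} form a bounded set in $X^s$, and the heights lie in a compact subset of $\cO$. Propositions~\ref{P:exist}, \ref{P:equiv}, and~\ref{P:press} give a solution of \eqref{euler} on a uniform interval $[0,T_*]$, with the bound in (i). Its continuity in time at level $s$ is proved below. Any two $H^s$ solutions are admissible for a large enough $\cO$, so \eqref{diff} gives uniqueness.

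\emph{Persistence.} Let $U$ be an admissible solution on $[0,T]$ with $U(0)\in X^{s_1}$. By Proposition~\ref{P:exist} at level $s_1$ and by \eqref{diff}, $U$ is admissible at level $s_1$ for a short time. As long as this holds, \eqref{high} at level $s_1$ gives
\begin{equation}\label{persist}
\norm{U(t)}_{X^{s_1}}\les1+\norm{U(0)}_{X^{s_1}},
\end{equation}
with a constant that depends only on the low norms. The set $h([0,T])$ is compact in $\cO$. We can therefore reapply Proposition~\ref{P:exist} with a fixed time step, and \eqref{persist} holds on $[0,T]$. The same argument works for any exponent in $(s,s_1]$.

\emph{Continuity.} Define smoothing operators $S_j$ as follows. On $h$ and $f$, use the spectral projection onto $\Lambda\le2^j$. On $w$, extend to $\cM$, project to frequencies at most $2^j$, restrict to $\Om$, and apply $\PP$. These operators preserve the condition $\Pi f=0$. The seminorms
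\[
c_j(U_0)=2^{-j(s_1-s)}\big(\norm{S_jU_0}_{X^{s_1}}+\norm{S_{j+1}U_0}_{X^{s_1}}\big)+2^{j(s-s_0)}\norm{(S_{j+1}-S_j)U_0}_{X^{s_0}}
\]
satisfy $\sum_jc_j(U_0)^2\les\norm{U_0}_{X^s}^2$. In particular, the tails of this series are uniformly small on compact subsets of $X^s$.

For $j\ge j_0$, with $j_0$ independent of the data, the $S_jU_0$ again form a set as in Proposition~\ref{P:exist}. Decreasing $T_*$ once, we may assume that the corresponding solutions $U^j$ exist on $[0,T_*]$ with uniformly bounded low norms. Set $c_j'=c_j(U_0)+2^{-j(s_1-s)}$. By \eqref{persist} and \eqref{diff},
\[
\norm{U^{j+1}-U^j}_{X^{s_1}}\les2^{j(s_1-s)}c_j',\qquad\norm{U^{j+1}-U^j}_{X^{s_0}}\les2^{-j(s-s_0)}c_j',
\]
and $U^j\to U$ in $CX^{s_0}$. Since $X^s$ is the real interpolation space between $X^{s_0}$ and $X^{s_1}$ with second index $2$, we obtain
\[
\sup_{[0,T_*]}\norm{U-U^j}_{X^s}^2\les\sum_{i\ge j}(c_i')^2 .
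\]
For fixed $j$, the map $U_0\mapsto U^j$ is continuous from $X^s$ to $CX^s$, by interpolation between \eqref{diff} and \eqref{persist}. These maps converge to $U_0\mapsto U$ uniformly on compact sets. Hence $U\in CX^s$, and $U$ depends continuously on $U_0$. By Proposition~\ref{P:press} and the continuity of composition, this completes (i) and (ii).

For (iii), use the persistence argument, time reversibility, and the continuity in time just proved. Each application gains at least $1/4$ of a derivative, so finitely many applications reach $s'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Let $\xi$ be the flow of $V$. Since $V$ is tangent to $\pa\Om$ and bounded in $H^s$, the maps $\xi(t)$ are diffeomorphisms of $\Om$ that are bounded in $H^s$, with Jacobian bounded below \cite{BB,IKT}. From $D\Phi=v$ and $\Phi_0=\operatorname{id}$ we get $\eta=\Phi\circ\xi$. The claim now follows from Theorem~\ref{T1}(i) and $\pa_t(u\circ\eta)=-(\nabla p)\circ\eta$.
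\end{proof}

\section{Optimality of the exponents}\label{s:opt}

\subsection{The surface}

\begin{proof}[Proof of Theorem~\ref{T2}]
By iteration we may assume that $s\le r+1/4$. Choose $m>d/2+1$ with $m<r<s\le m+1/2$. Since $N$ is bounded in $H^m$, the hypothesis gives $f=v\cdot N\in L^2H^{s-1/2}$. Set $\psi=Gk$. By \eqref{S} and \eqref{tame},
\[
\pa_tf+\psi=g:=F-2V\cdot\nabla f-\nabla^2h(V,V)\in L^\infty H^{m-3/2}\subset L^\infty H^{s-2}.
\]
By Lemma~\ref{L:GL}, $\pa_t\psi=(\pa_tG)k+GLf\in L^2H^{s-7/2}$. Let $0\ne\chi\in C_c^\infty(0,T)$, and let $S_j$ be the spectral projection onto $\Lambda\le2^j$. With $(\cdot,\cdot)$ the inner product of $H^{s-2}$, integration by parts in time gives
\[
\int\chi^2|S_j\psi|_{s-2}^2\,dt=\int\Big(\chi^2(S_j\psi,g)+2\chi\chi'(S_j\psi,f)+\chi^2(S_j\pa_t\psi,f)\Big)dt .
\]
The last inner product is at most $|\pa_t\psi|_{s-7/2}|f|_{s-1/2}$. By Cauchy's inequality, the left side is bounded uniformly in $j$. Hence there is a time at which both $Gk\in H^{s-2}$ and $u\in H^s$. At that time $h\in H^{s+1}$, by Lemmas~\ref{L:GL} and~\ref{L:K}. We conclude by Theorem~\ref{T1}(iii).
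\end{proof}

\subsection{The velocity}

We transplant norm inflation from $\RR^3$ into the channel. The input is the next statement.

\begin{lemma}[\cite{BL,Luo}]\label{L:R3}
Let $0<s\le5/2$ and $\ep>0$. There are $\bar t\in(0,\ep]$ and a solution $\bar u\in C([0,\bar t];H^\infty(\RR^3))$ of the Euler equations with
\[
\bar u(0)\in C_c^\infty,\qquad\norm{\bar u(0)}_{H^s}\le\ep,\qquad\norm{\bar u(\bar t)}_{\dot H^s}\ge1/\ep .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:R3}]
For $s<5/2$ this is \cite[Theorem~1.1]{Luo}. For $s=5/2$ we use the three-dimensional non-compact case of \cite{BL}, with zero background vorticity. It provides a classical solution $u$ with $\norm{u(0)}_{H^{5/2}}<\ep$ and $\curl u\in L^\infty_t(L^1\cap L^\infty)$, such that $\norm{\curl u(t)}_{\dot H^{3/2}}$ is unbounded on every interval $(0,t_0]$.

Suppose that the lemma fails for this $\ep$. Approximate $u(0)$ in $H^{5/2}$ by divergence-free fields in $C_c^\infty$ of norm at most $\ep$. The corresponding smooth solutions $u^j$ are then uniformly bounded in $H^{5/2}$ for $t\le\ep$, as long as they exist. They do exist up to time $\ep$, by the inequality $\norm{\nabla u}_{L^\infty}\le C(1+\norm{u}_{H^{5/2}})\log(e+\norm{u}_{H^4})$ and the $H^4$ energy estimate. Since $\norm{\nabla u}_{L^q}\le Cq$ for $q\ge2$ and all the velocities are uniformly bounded,
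\[
\frac{d}{dt}\norm{u^j-u}_{L^2}^2\le Cq\,\norm{u^j-u}_{L^2}^{2-2/q}.
\]
As in Yudovich's uniqueness argument \cite{Yu}, letting $j\to\infty$ and then $q\to\infty$ shows that $u^j(t)\to u(t)$ in $L^2$ for small $t$. Thus $u$ is bounded in $H^{5/2}$ near $t=0$, a contradiction.
\end{proof}

Assume \eqref{channel} with $b=0.05$. Fix a point $x_0$ at height $1/2$, and let $B_\rho$ be the ball of radius $\rho$ around it. The next lemma shows that vorticity confined to the interior, however large, barely moves the surface in a short time.

\begin{lemma}\label{L:quiet}
There are constants $T_1,C>0$ with the following property. Consider a smooth solution on $[0,T]$, $T\le T_1$, with $h(0)=0$ and $\norm{u_0}_0\le1$. Assume that $u_0$ and $\curl u(t)$, $0\le t\le T$, are supported in $B_{0.1}$. Then
\[
|h|_5+|f|_{3.5}\le Ct,\qquad\max|h|\le b/2,\qquad\norm{u}_{H^4(\Om(t)\setminus B_{0.2})}\le C .
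\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L:quiet}]
We use the earlier sections with the exponents $3.5$ and $4$, and argue by continuity. Assume that $|h|_5+|f|_{3.5}\le\ep_0$, where $\ep_0\le1$ is so small that $\max|h|\le b/2$. All constants in this proof are absolute. The energy $\frac12\int|u|^2+\operatorname{Area}(\Ga_h)$ is conserved, and the flat surface has the least area. Hence
\begin{equation}\label{energy}
\norm{u(t)}_{L^2}\le\norm{u_0}_{L^2}.
\end{equation}

Let $\chi_j\in C_c^\infty(B_{j/10})$ equal $1$ on $B_{j/10-0.05}$, for $j=2,3,4$. The field $u$ is harmonic outside $B_{0.1}$. By interior estimates, the divergence and curl of $(1-\chi_2)u$ are bounded in $H^3$. Its normal component is bounded in $H^{3.5}$. Decomposing its pullback as in \eqref{alpha}, and using \eqref{divcurl} and Lemma~\ref{L:ell}, we bound it in $H^4$.

Next let $\pi_1=(-\Delta_{\RR^3})^{-1}\pa_i\pa_j(\chi_3u_iu_j)$. By \eqref{energy}, all derivatives of $\pi_1$ are bounded on the support of $\nabla\chi_4$. The function $\pi-\chi_4\pi_1$ has homogeneous boundary data, and
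\[
-\Delta(\pi-\chi_4\pi_1)=\pa_i\pa_j\big((1-\chi_3)u_iu_j\big)+2\nabla\chi_4\cdot\nabla\pi_1+\pi_1\Delta\chi_4 .
\]
Since $\dive u=0$, the right side contains at most first derivatives of $u$, and only outside $B_{0.2}$. It is therefore bounded in $H^3$, and $\pi$ is bounded in $H^5$ outside $B_{0.4}$.

As in \eqref{tame} and \eqref{Vt}, it follows that $|V|_{3.5}+|F|_{3.5}+|\pa_tV|_2\le C$. Besides $h$ and $f$, these are the only quantities that enter Proposition~\ref{P:lin} and \eqref{Weq}. Thus $|R|_{3.5}\le C$. As $W(0)=0$, \eqref{linhigh} gives $\norm{W(t)}_{Z^4}\le Ct$. By \eqref{Lbar} with $h'=0$, Lemma~\ref{L:GL} with $m=4$, and \eqref{z}, we get $|h|_5+|f|_{3.5}\le Ct$. This improves the assumption if $CT_1\le\ep_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
It suffices to prove the inequalities up to constants independent of $\ep$, and we may assume that $\ep\le T_1$. Take $\bar u$ and $\bar t$ from Lemma~\ref{L:R3}. For a large parameter $j$, set
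\[
\mu=j^{5/2-s}\ge1,\qquad u_0(x)=\mu j^{-1}\bar u\big(0,j(x-x_0)\big),\qquad t_*=\bar t/\mu .
\]
This scaling preserves the $\dot H^s$ norm and multiplies the $L^2$ norm by $j^{-s}$, so $\norm{u_0}_s\le C\ep$. Let $u$ be the smooth solution given by Theorem~\ref{T1}. In the variables $\tau=\mu t$ and $\xi=j(x-x_0)$, the field $\tilde u=j\mu^{-1}u$ solves the Euler equations and has the same initial value as $\bar u$. Let $\tilde\omega$ and $\bar\omega$ be the vorticity vectors of $\tilde u$ and $\bar u$, and let $\mathcal S$ be the Biot--Savart operator on $\RR^3$.

We make the bootstrap assumptions that the solution exists and that
\begin{equation}\label{boot}
\norm{\tilde\omega-\bar\omega}_{H^3(\RR^3)}\le1,\qquad\operatorname{supp}\tilde\omega\subset\{|\xi|\le\rho\}
\end{equation}
on a subinterval of $[0,\bar t]$ starting at $0$. The first condition implies $\norm{\mathcal S\tilde\omega}_{L^\infty}\le C_*$, with $C_*$ depending only on $\bar u$. We fix $\rho$ so that the support of $\bar u(0)$ lies in the ball of radius $\rho-(C_*+1)\bar t-1$. Until the last paragraph, constants may depend on $\bar u$ but not on $j$.

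For large $j$, Lemma~\ref{L:quiet} applies. On $\{|\xi|<0.4j\}$ the field $\tilde u-\mathcal S\tilde\omega$ has zero divergence and curl, so it is harmonic. It is bounded in $L^2$ by \eqref{energy} and \eqref{boot}. Hence
\begin{equation}\label{harm}
\norm{\tilde u-\mathcal S\tilde\omega}_{C^4(\{|\xi|\le0.3j\})}\le Cj^{-3/2}.
\end{equation}
The support of $\tilde\omega$ thus moves with speed at most $C_*+1$ and stays within radius $\rho-1$. So does that of $\bar\omega$. The difference $e=\tilde\omega-\bar\omega$ solves
\[
\pa_\tau e+\tilde u\cdot\nabla e=e\cdot\nabla\tilde u+\bar\omega\cdot\nabla(\tilde u-\bar u)-(\tilde u-\bar u)\cdot\nabla\bar\omega,\qquad e(0)=0 .
\]
By \eqref{harm}, the $H^4$ norm of $\tilde u-\bar u$ on $\{|\xi|\le\rho\}$ is at most $C(\norm{e}_{H^3}+j^{-3/2})$. The $H^3$ energy estimate gives
\[
\frac{d}{d\tau}\norm{e}_{H^3}\le C\big(\norm{e}_{H^3}+j^{-3/2}\big),
\]
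and so $\norm{e}_{H^3}\le Cj^{-3/2}$. This improves \eqref{boot} for large $j$. Also, for fixed $j$, Lemma~\ref{L:quiet} and \eqref{harm} bound $(h,u)$ in $H^5\times H^4$, with $\max|h|\le b/2$. By Theorem~\ref{T1}, the solution therefore continues smoothly up to $t_*$. Moreover, $|h|_5\le Ct_*\le C\ep$, with the absolute constant of Lemma~\ref{L:quiet}.

Finally, with the cutoff $\chi_3$ above and a constant $c>0$ that depends only on $s$,
\[
\norm{u(t_*)}_{H^s(\Om(t_*))}\ge c\,\norm{\chi_3u(t_*)}_{\dot H^s(\RR^3)}=c\,\norm{\chi_3(x_0+\cdot/j)\,\tilde u(\bar t)}_{\dot H^s(\RR^3)} .
\]
As $j\to\infty$, the last function converges weakly in $L^2$ to $\bar u(\bar t)$. By lower semicontinuity, the left side is at least $c/(2\ep)$ for large $j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ai} A.~Ai, \emph{Improved low regularity theory for gravity-capillary waves}, arXiv:2308.16176.

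\bibitem{ABITZ} T.~Alazard, N.~Burq, M.~Ifrim, D.~Tataru, and C.~Zuily, \emph{Nonlinear interpolation and the flow map for quasilinear equations}, preprint, 2024.

\bibitem{ABZ} T.~Alazard, N.~Burq, and C.~Zuily, \emph{On the water-wave equations with surface tension}, Duke Math. J. 158 (2011).

\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{BS} J.~L.~Bona and R.~Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London Ser. A 278 (1975).

\bibitem{BL} J.~Bourgain and D.~Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015); arXiv:1307.7090.

\bibitem{BB} J.-P.~Bourguignon and H.~Brezis, \emph{Remarks on the Euler equation}, J. Funct. Anal. 15 (1974).

\bibitem{CL} A.~Castro and D.~Lannes, \emph{Well-posedness and shallow-water stability for a new Hamiltonian formulation of the water waves equations with vorticity}, Indiana Univ. Math. J. 64 (2015).

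\bibitem{ChS} C.~H.~A.~Cheng and S.~Shkoller, \emph{Solvability and regularity for an elliptic system prescribing the curl, divergence, and partial trace of a vector field on Sobolev-class domains}, J. Math. Fluid Mech. 19 (2017).

\bibitem{CS} D.~Coutand and S.~Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. 20 (2007).

\bibitem{DE} M.~M.~Disconzi and D.~G.~Ebin, \emph{The free boundary Euler equations with large surface tension}, arXiv:1506.02094.

\bibitem{DK} M.~M.~Disconzi and I.~Kukavica, \emph{A priori estimates for the free-boundary Euler equations with surface tension in three dimensions}, arXiv:1708.00086.

\bibitem{DKT} M.~M.~Disconzi, I.~Kukavica, and A.~Tuffaha, \emph{A Lagrangian interior regularity result for the incompressible free boundary Euler equation with surface tension}, arXiv:1910.13542.

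\bibitem{HLY} C.~Hao, T.~Luo, and S.~Yang, \emph{Classification of finite-time blow-up mechanisms for the incompressible free-boundary Euler equations with surface tension}, arXiv:2507.10032.

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru, and M.~A.~Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

\bibitem{IK} M.~Ignatova and I.~Kukavica, \emph{On the local existence of the free-surface Euler equation with surface tension}, Asymptot. Anal. 100 (2016).

\bibitem{IKT} H.~Inci, T.~Kappeler, and P.~Topalov, \emph{On the regularity of the composition of diffeomorphisms}, Mem. Amer. Math. Soc. 226 (2013).

\bibitem{Ka} T.~Kato, \emph{Linear evolution equations of ``hyperbolic'' type}, J. Fac. Sci. Univ. Tokyo Sect. I 17 (1970).

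\bibitem{La} D.~Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005).

\bibitem{LZ} C.~Luo and K.~Zhou, \emph{A generalized Beale--Kato--Majda breakdown criterion for the free-boundary problem in Euler equations with surface tension}, arXiv:2302.08125.

\bibitem{Luo} X.~Luo, \emph{Illposedness of incompressible fluids in supercritical Sobolev spaces}, arXiv:2404.07813.

\bibitem{PN} T.~de~Poyferr\'e and Q.-H.~Nguyen, \emph{Strichartz estimates and local existence for the gravity-capillary waves with non-Lipschitz initial velocity}, arXiv:1507.08918.

\bibitem{Sch} B.~Schweizer, \emph{On the three-dimensional Euler equations with a free boundary subject to surface tension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).

\bibitem{SZ1} J.~Shatah and C.~Zeng, \emph{Geometry and a priori estimates for free boundary problems of the Euler equation}, Comm. Pure Appl. Math. 61 (2008).

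\bibitem{SZ2} J.~Shatah and C.~Zeng, \emph{Local well-posedness for fluid interface problems}, Arch. Ration. Mech. Anal. 199 (2011).

\bibitem{WZZZ} C.~Wang, Z.~Zhang, W.~Zhao, and Y.~Zheng, \emph{Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary}, arXiv:1507.02478.

\bibitem{Yu} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. i Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
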